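\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\C{{\mathbb{C}}}
\def\Q{{\mathbb{Q}}}
\def\A{{\mathbb{A}}}
\def\PP{{\mathbb{P}}}
\def\cO{{\mathcal{O}}}
\def\cC{{\mathcal{C}}}
\def\cP{{\mathcal{P}}}
\def\cW{{\mathcal{W}}}
\def\cX{{\mathcal{X}}}
\def\cY{{\mathcal{Y}}}
\def\cA{{\mathcal{A}}}
\def\cN{{\mathcal{N}}}
\def\cT{{\mathcal{T}}}
\def\oH{{\overline{H}}}
\def\hH{{\widehat{H}}}
\def\vphi{\varphi}
\def\eps{\varepsilon}
\def\ev{\mathrm{ev}}
\def\Hom{\mathrm{Hom}}
\def\Hilb{\mathrm{Hilb}}
\def\Spec{\mathop{\mathrm{Spec}}}
\def\coker{\mathop{\mathrm{coker}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title[Meromorphic functions and stable Chow rings]{Pairs of meromorphic functions and stable Chow rings of Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study algebraic cycles on spaces of meromorphic functions of an arbitrary fixed degree $n$ as the genus grows. We prove that the stable rational Chow ring, defined as an inverse limit, is generated by the classes $\kappa_1,\dots,\kappa_{\lfloor n/2\rfloor-1}$. For functions with any fixed collection of passports and simple remaining critical values, this ring is $\Q$. The proof uses a second function on the same curve. We show that if the plane curve traced by the two functions has few singularities, then every cycle on the space of such pairs is tautological.
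\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In~\cite{i} and~\cite{sh}, Ionel and Shadrin use spaces of meromorphic functions to compute intersections on moduli spaces of curves. The cycles in their arguments are defined by ramification conditions, and the arguments consist in trading these cycles for cotangent classes. Kazarian and Lando~\cite{kl} developed a general intersection theory for cycles of this kind. It is natural to ask whether a space of meromorphic functions carries any other cycles.

In general it does: there are nontautological classes on the space of functions of degree $4$ and genus $12$, see~\cite{cl1,cl2}. But one expects that such classes do not persist as the genus grows, by analogy with Mumford's conjecture on the stable cohomology of moduli spaces of curves, proved by Madsen and Weiss~\cite{mw}. We prove a theorem of this type for the Chow rings of Hurwitz spaces of every degree. The paper has two main results.

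\subsection{Stable Chow rings of Hurwitz spaces}
Let $H_g$ be the space of functions of degree $n$ on curves of genus $g$, with simple labeled poles and with prescribed passports over several moving values. Let $H_g^\circ$ be its open part where all other critical values are simple. One increases the genus by bringing new critical values in from infinity. This gives restriction maps from the Chow ring in a larger genus to the Chow ring in a smaller genus, and we call the inverse limit the \emph{stable Chow ring}.

Theorem~\ref{main} says that any class, of any codimension, becomes a polynomial in $\kappa_1,\dots,\kappa_{\lfloor n/2\rfloor-1}$ when it is restricted to genus $g$ from a sufficiently large genus. The bound is explicit and linear in $g$. It follows that the stable Chow ring of the spaces $H_g^\circ$ is $\Q$ (Corollary~\ref{limit}).

For $n=3$ the Chow rings of Hurwitz spaces were studied by Patel and Vakil~\cite{pv}. For $n\leq 5$, Canning and Larson~\cite{cl1,cl2} proved that all classes of codimension up to about $g/n$ are tautological (for $n=4$, away from the locus of composite functions). Their proofs rest on parametrizations of covers that are specific to these degrees. For arbitrary $n$, the results that we know concern codimension one~\cite{ll2,w} or homology~\cite{evw,b,ll1,ll2}.

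Landesman and Levy conjecture that the Chow groups of Hurwitz spaces stabilize, and that the stable groups vanish in positive codimension~\cite[Conjectures 1.6.7 and 1.6.8]{ll1}. Corollary~\ref{limit} gives the second assertion for the spaces $H_g^\circ$, with the stable group understood as the inverse limit. We do \emph{not} prove the first assertion, so we do not show that the Chow group of an individual space of large genus vanishes. By our theorem, this would follow if the restriction maps were eventually injective or eventually surjective.

\subsection{Pairs of meromorphic functions}
A second function $y$ on the domain of $f$ satisfies an algebraic equation $F(f,y)=0$. The space of pairs $(f,y)$ is thus a variety of Severi type. Theorem~\ref{severi} says that its whole Chow ring is generated by $\kappa$-classes, provided that the $\delta$-invariant of the curve $F=0$ is small compared with the degree of $y$. No limit is taken here, and the curve may have singularities of any type. Natural divisor classes on Severi varieties were studied by Diaz and Harris~\cite{dh}.

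The proof combines two known ideas. The first is the description of plane curves with a given conductor, due to de Jong and van Straten~\cite{js} and Mond and Pellikaan~\cite{mp}. We use it to show that the Chow group is spanned by cycles defined by conditions at the singular points. The second is Kazarian's principle that such cycles are given by universal formulas~\cite{ka}. We prove both statements in the form that we need.

For a given $f$, the curve $F=0$ usually has far too many singularities for Theorem~\ref{severi}. However, one can add to $F$ a small term of large degree which preserves the singularities and creates new critical values near infinity. This is how Theorem~\ref{main} follows.

\subsection{Organization of the paper}
Section~\ref{sec-def} contains the definitions of the Hurwitz spaces and of the restriction maps. Theorem~\ref{main} and its corollaries are stated in Section~\ref{sec-main}. In Section~\ref{sec-pairs} we introduce the spaces of pairs and state Theorem~\ref{severi}, which is proved in Section~\ref{sec-proof2}. Theorem~\ref{main} is proved in Section~\ref{sec-proof1}.

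We work over $\C$. By $A^*$ we denote the Chow ring with rational coefficients; for Deligne--Mumford stacks and quotient stacks see~\cite{v,eg}. Throughout, $S$ is an arbitrary smooth variety. The main case is that of a point.

\section{Definition of Hurwitz spaces}\label{sec-def}

We define the spaces in Section~\ref{spaces}, their tautological classes in Section~\ref{classes}, and the maps that change the genus in Sections~\ref{tails} and~\ref{maps}.

\subsection{The spaces}\label{spaces}
Fix $n\geq 2$, $m\geq 0$, and passports $A_1,\dots,A_m$. Here $A_j=(a^j_1,\dots,a^j_{l_j})$ is a partition of $n$. Put
\begin{equation}
e=\frac{n(n-1)}{2},\qquad \zeta=\exp(2\pi\sqrt{-1}/n).
\end{equation}

A point of $H_g$ is a smooth connected projective curve $C$ of genus $g$, with a function $f\colon C\to\PP^1$ of degree $n$ and distinct labeled points $p_i$, $x^j_i$ such that
\begin{equation}
f^{-1}(\infty)=p_1+\dots+p_n,\qquad f^{-1}(z_j)=\sum_{i=1}^{l_j}a^j_ix^j_i
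\end{equation}
for some distinct $z_1,\dots,z_m\in\C$. We call these $m+1$ fibers \emph{special}. The ramification over the other points is arbitrary, and we do not divide by automorphisms of the target. The space $H_g$ is a smooth scheme of finite type, possibly empty or disconnected. By $H_g^\circ\subset H_g$ we denote the open set where every critical value other than $z_1,\dots,z_m$ has passport $(2,1,\dots,1)$.

\subsection{Tautological classes}\label{classes}
Let $\pi\colon\cC\to H_g$ be the universal curve. Put
\begin{equation}
\psi=c_1(\omega_\pi),\qquad \xi=c_1(f^*\cO(1))=[p_1]+\dots+[p_n],\qquad \kappa_j=\pi_*\psi^{j+1}.
\end{equation}

If $f$ has constant local degree $a$ along a section or an \'etale multisection of $\pi$, then the leading Taylor coefficient of $f$ (of $1/f$ at a pole) trivializes $\omega_\pi^{\otimes a}$ there. So $\psi$ restricts to zero on it. This is Ionel's lemma~\cite{i} for a parametrized target. In particular,
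\begin{equation}\label{xi}
\xi\psi=0,\qquad \xi^2=0.
\end{equation}

On a fiber power $\cC^r$, with points $q_1,\dots,q_r$, we have the classes $\psi_i$, $\xi_i$ and the diagonals $\Delta_{ij}$, with $\Delta_{ij}^2=-\psi_i\Delta_{ij}$. A monomial in these classes is a partial diagonal times a monomial in $\psi$ and $\xi$ on each of its factors. Hence its push-forward to $H_g$ is a polynomial in $\kappa_1,\kappa_2,\dots$.

\begin{lemma}\label{vanishing}
We have $\kappa_j=0$ on $H_g$ for $j\geq\lfloor n/2\rfloor$, and $\kappa_j=0$ on $H_g^\circ$ for $j\geq 1$.
\end{lemma}

\begin{proof}
We follow Faber's method~\cite{f}. Let $r=\lfloor n/2\rfloor+1\geq 2$, and let $E$ be the bundle on $\cC^r$ whose fiber is the space of sections of $f^*\cO(1)$ on the divisor $2q_1+\dots+2q_r$. This divisor has degree greater than $n$, so it lies in no fiber of $f$. Therefore $H^0(\PP^1,\cO(1))$ is a trivial subbundle of $E$ of rank two, and $c_{2r-1}(E)=0$.

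The Chern roots of $E$ are $\alpha_i=\xi_i-2\sum_{j<i}\Delta_{ji}$ and $\beta_i=\alpha_i+\psi_i$. By~\eqref{xi}, $\alpha_1\beta_1=0$, so $c_{2r-1}(E)=(2\xi_1+\psi_1)\prod_{i\geq 2}\alpha_i\beta_i$. On the locus $q_1=\dots=q_{i-1}$ we have
\[
\alpha_i\beta_i=-2(i-1)\Delta_{1i}\bigl(2\xi_1+(2i-1)\psi_1\bigr).
\]
Multiplying these for $i=2,\dots,r$ and using~\eqref{xi} again, we get
\[
0=(-2)^{r-1}(r-1)!\,(2r-1)!!\;\Delta_{12}\cdots\Delta_{1r}\,\psi_1^r.
\]
Thus $\psi^r=0$ on $\cC$, which proves the first statement.

Over $H_g^\circ$, the class $\psi+2\xi$ is represented by the ramification divisor of $f$. Its components are \'etale multisections with constant local degree, so $\psi$ restricts to zero on them. Hence $\psi^2=0$.
\end{proof}

\subsection{Tails}\label{tails}
We enlarge $H_g$ to a space $\oH_g$ by allowing the target to be a chain $R_0\cup\dots\cup R_s$ of projective lines, where $\infty\in R_{i-1}$ is glued to $0\in R_i$. The line $R_0$ is parametrized and contains $z_1,\dots,z_m$; the other lines are taken up to scaling. We require the cover to be finite and \'etale over the nodes and over $\infty\in R_s$, and the preimage of each $R_i$ to be smooth and connected. The points $p_i$ now lie over $\infty\in R_s$.

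Apart from the marking of the special fibers, this is an open part of the space of relative stable maps~\cite{li}. A deformation of such a cover consists of a deformation of the target and of deformations of the germs of $f$ at the critical points. Hence $\oH_g$ is a smooth Deligne--Mumford stack. The complement of $H_g$ is a normal crossings divisor, whose local equations are the smoothing parameters of the nodes of the target.

For $N\geq 1$, let $T_N$ be the smooth projective curve
\begin{equation}\label{tail}
w^n=1+v^{Nn}
\end{equation}
with the function $v$. Its genus is $Ne-n+1$. We label its points over $0$ by $w=\zeta^i$, and its points over $\infty$ by $w/v^N=\zeta^i$. Gluing the points $p_i$ to the points of $T_N$ over $0$, we obtain a morphism
\begin{equation}
\iota_N\colon\oH_g\to\oH_{g+Ne}.
\end{equation}

\subsection{The restriction maps}\label{maps}
Given $\alpha\in A^*(H_{g+Ne}\times S)$, choose an extension $\overline\alpha$ to $\oH_{g+Ne}\times S$ and put
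\begin{equation}
s_N(\alpha)=(\iota_N^*\overline\alpha)|_{H_g\times S}.
\end{equation}
This is the algebraic version of the usual topological stabilization, in which a fixed configuration of critical values is placed near the boundary of a disk.

\begin{lemma}\label{well-defined}
The map $s_N$ is a well-defined homomorphism of $A^*(S)$-algebras. We have $s_N(\kappa_j)=\kappa_j$ for $j\geq 1$, and $s_Ns_{N'}=s_{N+N'}$. The map $s_N$ descends to a map $A^*(H^\circ_{g+Ne}\times S)\to A^*(H^\circ_g\times S)$.
\end{lemma}

\begin{proof}
The image $\iota_N(H_g)$ lies in the smooth part of the boundary divisor. The pull-back of its normal bundle is $T_\infty R_0\otimes T_0R_1$, which is trivial. So a class supported on the boundary pulls back to zero, and $s_N$ is well defined.

Extend $\kappa_j$ by means of the dualizing sheaf. On $\cC$ this sheaf has class $\psi+\xi$, and on the tail it is pulled back from the curve $T_N$. By~\eqref{xi}, $s_N(\kappa_j)=\kappa_j$.

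If the tail varies in a family over an open set $U\subset\A^1$, then the pull-back of $\overline\alpha$ does not change, because $A^*(H_g\times S)\to A^*(H_g\times S\times U)$ is surjective. Now $s_Ns_{N'}$ is the pull-back corresponding to the chain $T_N\cup T_{N'}$. This chain is the limit at $\eps=0$ of the curves
\[
w^n=1+v^{Nn}+\eps^{N'n}v^{(N+N')n};
\]
the second component is seen in the coordinates $\eps v$, $w/v^N$. For $\eps\neq 0$, a rescaling of $v$ turns this curve into a member of the family $w^n=1+bv^{Nn}+v^{(N+N')n}$, which contains $T_{N+N'}$. Hence $s_Ns_{N'}=s_{N+N'}$.

For $n=2$, the function $v$ on $T_N$ has only simple critical values. For $n\geq 3$, we may replace $T_N$ by the smooth curve $w^n+bvw=1+v^{Nn}$ with general $b$. A trinomial $w^n+c_1w+c_0\neq w^n$ has at most one multiple root, and this root is double. So the new tail has only simple critical values. With this tail, the image of $H_g^\circ$ does not meet the closure of $H_{g+Ne}\setminus H^\circ_{g+Ne}$. The last statement follows by excision.
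\end{proof}

\section{Stable Chow rings of Hurwitz spaces}\label{sec-main}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $N\geq 4g+4n(m+1)$. Then the image of
\[
s_N\colon A^*(H_{g+Ne}\times S)\to A^*(H_g\times S)
\]
is the $A^*(S)$-subalgebra generated by $\kappa_1,\dots,\kappa_{\lfloor n/2\rfloor-1}$.
\end{theorem}

In the following corollary, the limits are taken in each codimension, with respect to the maps $s_1$.

\begin{corollary}\label{limit}
For every degree $n$, every collection of passports, and every $g$, the ring $\varprojlim_N A^*(H_{g+Ne})$ is generated by $\kappa_1,\dots,\kappa_{\lfloor n/2\rfloor-1}$. Moreover,
\begin{equation}
\varprojlim_N A^d(H^\circ_{g+Ne})=0\qquad\text{for all } d>0.
\end{equation}
\end{corollary}

We do not address the algebraic independence of the generators. Their number should be compared with the topological results of~\cite{b,bcp}. There the stable cohomology of such Hurwitz spaces is that of the double loop space of a space whose cohomology ring has minimal generators in degrees $2,4,\dots,2\lfloor n/2\rfloor$.

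\subsection{Zero-cycles and cohomology}
The factor $S$ allows us to apply the theorem to correspondences.

\begin{corollary}\label{points}
Let $N\geq 4g+4n(m+1)$, and let $\hH$ be a smooth proper Deligne--Mumford stack containing $\oH_{g+Ne}$ as a dense open substack. Then all points of $\iota_N(H_g)$ have the same class in $A_0(\hH)$. Moreover, the pull-back to $H_g$ of any class in $H^*(\hH,\Q)$ is a polynomial in the $\kappa$-classes.
\end{corollary}

\section{Pairs of meromorphic functions}\label{sec-pairs}

\subsection{The space of pairs}
For $k\geq 1$, let $\cP_{g,k}$ be the scheme parametrizing a point of $H_g$, a number $\lambda\in\C^*$, and a meromorphic function $y$ on $C$, regular away from the points $p_i$, such that
\begin{equation}\label{conditions}
(y/f^k)(p_i)=\lambda\zeta^i,\qquad y(x^j_i)=i,\qquad dy(x^j_i)\neq 0\ \text{ if }a^j_i>1.
\end{equation}
Let $B\subset\A^{m+1}$ be the open set of all possible $(z_1,\dots,z_m,\lambda)$.

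Let $\Sigma$ be the total space of $\cO_{\PP^1}(k)$. It has two affine charts, with coordinates $(z,y)$ and $(u,w)=(1/z,y/z^k)$. The two functions give a map
\[
\vphi=(f,y)\colon C\to\Sigma.
\]
By~\eqref{conditions}, $\vphi$ is an embedding over a neighborhood of $\infty,z_1,\dots,z_m$. So $C$ is the normalization of the curve $Y=\vphi(C)$, and $Y$ is smooth along the special fibers.

The equation $F(z,y)$ of $Y$ is the characteristic polynomial of $y$ over $\C[z]$. Give $z$ and $y$ weights $1$ and $k$. Then
\begin{equation}\label{equation}
\begin{gathered}
F=y^n-\lambda^nz^{kn}+(\text{terms of weight less than }kn),\\
F(z_j,y)=\prod_{i=1}^{l_j}(y-i)^{a^j_i}.
\end{gathered}
\end{equation}
The push-forward of $\cO_Y$ to $\PP^1$ is $\bigoplus_{i=0}^{n-1}\cO(-ik)$. Therefore the sheaf $\vphi_*\cO_C/\cO_Y$ has length
\begin{equation}\label{delta}
\delta=ke-n+1-g.
\end{equation}

\subsection{The Chow ring of the space of pairs}

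\begin{theorem}\label{severi}
If $n(k+1-m)>3\delta$, then $\cP_{g,k}$ is smooth, and $A^*(\cP_{g,k}\times S)$ is generated as an $A^*(S)$-algebra by the $\kappa$-classes.
\end{theorem}

\subsection{Examples}
If $\delta=0$, then $C=Y$. The conditions~\eqref{equation} are affine linear, so $\cP_{g,k}$ is open in an affine bundle over $B$, and its Chow groups vanish in positive codimension. If $\delta=1$, the same holds over an open part of $\A^2\times B$, since it is a linear condition on $F$ to be singular at a given point.

For larger $\delta$, the space contains strata of curves with arbitrarily complicated singularities, and these singularities have moduli. We shall not need to know anything about these moduli.

\section{Proof of Theorem~\ref{severi}}\label{sec-proof2}

We write $\cP=\cP_{g,k}$ and $\ell=2\delta$, and denote by $\cC$ the universal curve over $\cP$. In Sections~\ref{local} and~\ref{smooth}, we define a space of local data and compare it with $\cC^\ell$. In Sections~\ref{cond} and~\ref{fibers}, we divide $\cP$ into linear pieces according to the conductor. In Section~\ref{end2}, we show that the closures of these pieces span the Chow group and have tautological classes.

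\subsection{The space of local data}\label{local}
An \emph{ordered curvilinear scheme} over a base is a finite scheme $Z$ with sections $q_1,\dots,q_\ell$ which is locally on the base isomorphic to
\[
\Spec\cO[t]\big/\textstyle\prod_{i=1}^\ell(t-t_i),\qquad q_i=\{t=t_i\}.
\]
An example is the divisor $q_1+\dots+q_\ell$ on a family of smooth curves.

The characteristic polynomial of any function on $Z$ has as its roots the values of the function at the $q_i$. So presentations of $Z$ in the above form correspond to generators $t$ of the algebra $\cO_Z$, and these form an open set in the vector bundle $\cO_Z$. Hence ordered curvilinear schemes form a smooth algebraic stack, with smooth chart $\A^\ell\ni(t_1,\dots,t_\ell)$.

Let $\cW$ be the stack of ordered curvilinear schemes $Z$ with a map $\vphi\colon Z\to\Sigma$. It is smooth, because $\Sigma$ is smooth. It is a quotient stack by $GL_\ell$, because automorphisms act faithfully on $\cO_Z$. On $\cW$ we have the Cartier divisors
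\[
\Delta_{ij}=\{q_i=q_j\},\qquad \xi_i=\{\vphi(q_i)\text{ lies over }\infty\}.
\]

\begin{lemma}\label{chow-W}
The $A^*(S)$-algebra $A^*(\cW\times B\times S)$ is generated by the classes $\Delta_{ij}$ and $\xi_i$.
\end{lemma}

\begin{proof}
The factor $B$ is open in an affine space, so we may omit it. Stratify $\cW$ by the partition of $\{1,\dots,\ell\}$ into blocks of coinciding points, and by the set of blocks lying over $\infty$. Each stratum is open in a transversal intersection of some of the divisors $\Delta_{ij}$, $\xi_i$. The rest of this intersection consists of strata of larger codimension.

On a stratum, $Z$ is a disjoint union of schemes $\Spec\C[t]/t^b$, one for each block of size $b$. On a block, the map $\vphi$ is given by two elements of $\C[t]/t^b$. They are arbitrary $(z,y)$ if the block is not over $\infty$, and $(u,w)$ with $u(0)=0$ if it is. So the stratum is the quotient of a vector space by a linear action of the group $\prod\mathrm{Aut}(\C[t]/t^b)$.

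This group is an extension of a torus by a unipotent group. The torus has one factor for each block with $b\geq 2$, acting by $t\mapsto ct$. It follows that the Chow ring of the product of the stratum with $S$ is generated over $A^*(S)$ by the first Chern classes of the characters $c$, see~\cite{eg}. If $i\neq j$ belong to the block, then $c$ is the character by which the equation $t_i-t_j$ of $\Delta_{ij}$ transforms. So its Chern class is, up to sign, the restriction of $\Delta_{ij}$.

Thus each class on a stratum extends to a class on the intersection of divisors containing it, whose push-forward is a polynomial of the required form. The lemma follows by excision and induction on the strata.
\end{proof}

\subsection{The evaluation map}\label{smooth}
Restricting $\vphi$ to the divisor $Z=q_1+\dots+q_\ell$, we obtain a morphism
\begin{equation}
\ev\colon\cC^\ell\to\cW\times B.
\end{equation}
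It pulls back $\Delta_{ij}$ and $\xi_i$ to the classes with the same names.

\begin{lemma}\label{ev-smooth}
The morphism $\ev$ is smooth at every point where $Z$ does not meet the special fibers. In particular, $\cP$ is smooth.
\end{lemma}

\begin{proof}
We check the infinitesimal lifting criterion. Suppose that we are given a family over an Artinian ring, and a lifting of $(Z,q_i,\vphi|_Z,z_j,\lambda)$ to a small extension of the ring. On small affine open sets of $C$, the curve with its marked points and the embedding of $Z$ can be lifted. The map $\vphi$ can be lifted too, since we prescribe only the restrictions of its coordinates to finite subschemes, at pairwise distinct places.

Put $\cT=T_C(-Z-\sum p_i-\sum x^j_i)$. Let $\cN\subset\vphi^*T_\Sigma(-Z)$ be the sheaf of fields that vanish at all $p_i$ and $x^j_i$, and whose $z$-component vanishes at $x^j_i$ to order at least $a^j_i$. The differential of $\vphi$ is an injection $\cT\to\cN$. The local liftings have no automorphisms, and their isomorphism classes form a torsor under $\cN/\cT$. So it suffices to prove that $H^1(C,\cN/\cT)=0$.

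Let $L=\sum l_j$. Since $\deg\vphi^*T_\Sigma=n(k+2)$, we have
\[
\deg\cN=nk-2\ell-mn-L,\qquad \deg\cT=2-2g-\ell-n-L.
\]
The map $\cT\to\cN$ does not vanish at $p_i$ and $x^j_i$. Elsewhere it vanishes to order $\mu-1$ at a branch of $Y$ of multiplicity $\mu$. Such a branch contributes at least $\mu-1$ to $\delta$. So the torsion of $\cN/\cT$ has length at most $\delta$, and the quotient by the torsion is a line bundle of degree at least
\[
2g-2+n(k+1-m)-3\delta>2g-2.
\]
This gives the required vanishing. Since $\cW\times B$ is smooth and $\cC^\ell\to\cP$ is smooth, $\cP$ is smooth as well.
\end{proof}

\subsection{The conductor}\label{cond}
We recall some standard facts about a curve $Y$ on a smooth surface, with normalization $C$. The conductor is the largest ideal $\cO_C(-D)$ of $\cO_C$ contained in $\cO_Y$. It has colength $\delta$ in $\cO_Y$, and $\deg D=2\delta$. Its dual as an $\cO_Y$-module is $\cO_C$. On the affine part of $C$, the divisor $D$ is the divisor of zeros of the vector field $F_y/df$.

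\begin{lemma}\label{length}
Let $Z$ be an effective divisor of degree $2\delta$ on $C$. Then the scheme-theoretic image $\vphi(Z)$ has length at least $\delta$, with equality if and only if $Z=D$.
\end{lemma}

\begin{proof}
The cokernel of $\cO_\Sigma\to\vphi_*\cO_Z$ is the quotient of $\vphi_*\cO_C/\cO_Y$ by the image of $\cO_C(-Z)$. So its length is at most $\delta$. Equality means that $\cO_C(-Z)\subset\cO_Y$, that is, $Z\geq D$. Since the degrees are equal, this means $Z=D$.
\end{proof}

The relative vector field $F_y/df$ is regular on the affine part of $\cC$. Indeed, $\cC$ is smooth, and a polar divisor would be a component of the ramification divisor, so it would give a pole on a general fiber. Hence the divisors $D$ form a relative Cartier divisor of degree $2\delta$, disjoint from the special fibers. The orderings of $D$ form a closed subscheme
\begin{equation}
\Gamma=\{q_1+\dots+q_\ell=D\}\subset\cC^\ell,
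\end{equation}
which is finite, flat, and surjective over $\cP$. The schemes $\vphi(D)$ have constant length $\delta$ and $\cP$ is reduced, so they form a flat family. We obtain a morphism
\begin{equation}
h\colon\cP\times S\to\Hilb^\delta(\A^2)\times B\times S.
\end{equation}

\subsection{The fibers of $h$}\label{fibers}
Let $\eta$ be a point of the target of $h$, not necessarily closed. Denote its residue field by $K$, and the fiber over it, with the reduced structure, by $V_\eta$.

\begin{lemma}\label{linear}
The fiber $V_\eta$ is an open subset of an affine space over $K$.
\end{lemma}

\begin{proof}
We may assume that $V_\eta$ is not empty. The point $\eta$ determines $z_j$, $\lambda$, and an ideal $I$ of colength $\delta$ in $R=K[z,y]$, whose zero set avoids the lines $z=z_j$. Call a nonzero $F\in I$ \emph{admissible} if every homomorphism $I/(F)\to R/(F)$ has image in $I/(F)$. This is the ring condition of~\cite{js}. We first show that it is linear, and then that it describes the fiber.

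By the Hilbert--Burch theorem~\cite[Theorem 1.4.17]{bh}, there is a resolution
\[
0\longrightarrow R^{r-1}\stackrel{\Theta}{\longrightarrow}R^r\longrightarrow I\longrightarrow 0,
\]
in which the last map takes a column $b$ to $\det(\Theta|b)$. Write $F=\det\Psi$, where $\Psi=(\Theta|a)$. Then $I/(F)=\coker\Psi$.

A homomorphism $I/(F)\to R/(F)$ is given by a row $\rho$ such that $\rho\Psi=F\sigma$ for some row $\sigma$. Equivalently, $\rho=\sigma\cdot\mathrm{adj}\,\Psi$. Such a row $\rho$ is divisible by $F$ if and only if $\sigma$ is a combination of the rows of $\Psi$. Therefore
\begin{equation}\label{dual}
\Hom\bigl(I/(F),R/(F)\bigr)\cong\coker\Psi^{t}.
\end{equation}
This module has $r$ generators. The $i$th one takes $b$ to the determinant of $\Psi$ with the $i$th column replaced by $b$. The last generator is the inclusion. So $F$ is admissible if and only if all minors of $\Psi$ of size $r-1$ involving the column $a$ belong to $I$. This condition is linear in $a$. Hence the admissible polynomials satisfying~\eqref{equation} form an affine space $\Lambda$ over $K$.

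Choose $a$ as an affine linear function on $\Lambda$. The same calculation applies to the universal polynomial $F$ over $\Lambda$. Let $\cA$ be the module~\eqref{dual} for this polynomial. The matrix $\Psi^t$ is injective on each fiber, so $\cA$ is flat over $\Lambda$, and its formation commutes with passing to a fiber. By the condition on the minors, $\cA$ is the algebra of endomorphisms of $I/(F)$. Away from the zeros of $I$, it is the structure sheaf of the curve $F=0$. It embeds in its restriction to this open set, so it is commutative.

Glue $\Spec\cA$ to the part of the curve $F=0$ in $\Sigma$ lying off the zeros of $I$. We get a flat proper family of curves over $\Lambda$. Let $\Lambda^\circ\subset\Lambda$ be the open set where the fiber is smooth and geometrically connected. Over a point of $\Lambda^\circ$, the fiber is the normalization of the curve $F=0$. The ring $R/(F)$ is Gorenstein, so by duality its colength in the module~\eqref{dual} is the length of $R/I$, which is $\delta$. Thus the fiber has genus $g$. Further, $I/(F)$ is an ideal of the normalization and has colength $\delta$ in $R/(F)$, so it is the conductor. The conditions~\eqref{equation} provide labeled points satisfying~\eqref{conditions}. So we have a morphism $\Lambda^\circ\to V_\eta$.

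Conversely, at a geometric point of $V_\eta$ the ideal $I/(F)$ is the conductor, and its dual is the normalization, which preserves it. So $F\in\Lambda^\circ$, and the curve $C$ is the one that we have constructed from $F$. Therefore taking the equation $F$ is a morphism inverse to $\Lambda^\circ\to V_\eta$.
\end{proof}

For example, if $I=(z,y)$, then $F$ is admissible if and only if $F\in(z,y)^2$. If $I=(z,y)^2$, then $F$ is admissible if and only if $F\in(z,y)^3$. These are the conductors of a node and of an ordinary triple point.

\subsection{End of the proof}\label{end2}
For a nonempty fiber $V_\eta$, let $\overline V_\eta$ be its closure in $\cP\times S$. It is irreducible by Lemma~\ref{linear}. Theorem~\ref{severi} follows from the next two lemmas.

\begin{lemma}
The classes $[\overline V_\eta]$ span $A^*(\cP\times S)$.
\end{lemma}

\begin{proof}
Let $X\subset\cP\times S$ be an irreducible subvariety, let $\eta$ be the image of its generic point, and let $W$ be the closure of $\eta$. We use induction on $\dim W$. If $X\neq\overline V_\eta$, then the fiber of $X$ over $\eta$ is a proper subvariety of $V_\eta$. By Lemma~\ref{linear}, it is rationally equivalent to zero in $V_\eta$. Taking closures, we see that $X$ is rationally equivalent to a cycle lying over a proper closed subset of $W$.
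\end{proof}

\begin{lemma}
Each class $[\overline V_\eta]$ is a polynomial in the $\kappa$-classes with coefficients in $A^*(S)$.
\end{lemma}

\begin{proof}
We write $\ev$ also for its product with the identity of $S$. Consider the points of $\cW\times B\times S$ at which $\vphi(Z)$ is a subscheme of $\A^2$ of length $\delta$. Each of them determines a point of $\Hilb^\delta(\A^2)\times B\times S$. Let $E_\eta$ be the set of those that determine $\eta$. By Lemma~\ref{length}, $\ev^{-1}(E_\eta)$ is the part $\Gamma_\eta$ of $\Gamma\times S$ lying over $V_\eta$.

The length of $\vphi(Z)$ can only drop under specialization. So it is at most $\delta$ on the closure $\overline E_\eta$, and Lemma~\ref{length} gives
\[
\ev^{-1}(\overline E_\eta)\subset\Gamma\times S.
\]
By Lemma~\ref{ev-smooth}, the map $\ev$ is smooth, and hence open, in a neighborhood of $\Gamma\times S$. Therefore $\ev^{-1}(\overline E_\eta)$ is the closure of $\Gamma_\eta$. Since $\Gamma\to\cP$ is finite and flat, every irreducible component of this closure is finite and surjective over $\overline V_\eta$.

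Choose an irreducible component $E$ of $\overline E_\eta$ that meets the image of $\ev$. By smoothness, $\ev^*[E]$ is the class of $\ev^{-1}(E)$, and this is a nonempty union of components of $\ev^{-1}(\overline E_\eta)$. So the push-forward of $\ev^*[E]$ to $\cP\times S$ is a positive multiple of $[\overline V_\eta]$.

On the other hand, by Lemma~\ref{chow-W}, $\ev^*[E]$ is a polynomial in $\Delta_{ij}$ and $\xi_i$ with coefficients in $A^*(S)$. By Section~\ref{classes}, its push-forward has the required form.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec-proof1}

In Section~\ref{second}, we choose a second function. In Section~\ref{perturb}, we smooth the tail by perturbing the equation $F$. The theorem and its corollaries are deduced in Sections~\ref{end1} and~\ref{corollaries}. We may assume that $H_g$ is not empty.

\subsection{Choice of the second function}\label{second}
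Put $k=\lceil 2g/n\rceil+2m+1$, and let $\cP'\subset\cP_{g,k}$ be given by $\lambda=1$. The divisor $(k-1)\sum p_i-2\sum x^j_i$ has degree at least $2g$, so it has no $H^1$. Hence the leading coefficients of $y$ at the $p_i$ and its $1$-jets at the $x^j_i$ can be prescribed independently.

It follows that $\cP'$ is an affine bundle over the product of the punctured cotangent line bundles at the points $x^j_i$ with $a^j_i>1$. These line bundles on $H_g$ are torsion, by Section~\ref{classes}. So $\cP'$ is smooth, and the pull-back
\begin{equation}\label{iso}
A^*(H_g\times S)\to A^*(\cP'\times S)
\end{equation}
is an isomorphism.

Define $\delta$ by~\eqref{delta}. It does not change when $(g,k)$ is replaced by $(g+Ne,k+N)$. The hypothesis of Theorem~\ref{main} gives $N\geq 2nk$. Since $\delta<kn(n-1)/2$ and $k>m$, we obtain
\begin{equation}\label{bounds}
n(k+N+1-m)>3\delta,\qquad (k+N)n\geq 2kn(n-1)+m.
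\end{equation}
By the first inequality, Theorem~\ref{severi} applies to $\cP_{g+Ne,k+N}$.

\subsection{Perturbation of the equation}\label{perturb}

\begin{lemma}\label{family}
There is a Zariski open neighborhood $U$ of $\cP'\times\{0\}$ in $\cP'\times\A^1$ and a morphism $\mu\colon U\to\oH_{g+Ne}$ with the following properties. On $\cP'\times\{0\}$, it is the projection to $H_g$ followed by $\iota_N$. On the complement of $\cP'\times\{0\}$, it factors through $\cP_{g+Ne,k+N}$.
\end{lemma}

\begin{proof}
By~\eqref{equation}, the discriminant of $F$ with respect to $y$ is a polynomial in $z$ of degree $kn(n-1)$, whose leading coefficient is a nonzero constant. Divide it by this constant and call the result $d(z)$. Put
\[
P(z)=z^b\,d(z)^2\prod_{j=1}^m(z-z_j),
\]
where $b$ is chosen so that $\deg P=(k+N)n$. By~\eqref{bounds}, $b\geq 0$. Let $\eps$ be the coordinate on $\A^1$, and consider the curves
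\begin{equation}\label{perturbed}
F(z,y)=\eps^{Nn}P(z).
\end{equation}

As the family of targets we take the blow-up of $\PP^1\times\A^1$ at $(\infty,0)$. It has three charts, with coordinates $(z,\eps)$, $(u,v)$, and $(v^{-1},\eps)$, where $u=1/z$ and $v=\eps z$. In the second chart we use the variable $w=u^ky$, and~\eqref{perturbed} becomes
\begin{equation}\label{chart}
\widetilde F(u,w)=v^{Nn}\widetilde P(u),\qquad \widetilde F(0,w)=w^n-1,\quad \widetilde P(0)=1.
\end{equation}
In the third chart we use $w'=w/v^N$ and divide~\eqref{chart} by $v^{Nn}$. We get a monic equation for $w'$, which is $(w')^n=1$ at $v^{-1}=0$. These equations define a finite flat cover $\cY$ of degree $n$ of the family of targets over $\cP'\times\A^1$. Let $\cX$ be its normalization. We examine $\cX$ along $\eps=0$.

Over the exceptional line $u=0$, equation~\eqref{chart} is the equation~\eqref{tail} of $T_N$. The cover $\cY$ is \'etale over the node and over $v=\infty$. At the other points of $T_N$, it is smooth over $\cP'\times\A^1$. So $\cX=\cY$ near the tail.

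Now consider a disk $|z|<c$ containing all the roots of $P$. The polynomial $d$ lies in the ideal $(F,F_y)$. So on the affine part of the universal curve over $\cP'$ we have $P(f)=F_y^2Q$ for some regular function $Q$. Write
\[
F(z,y+t)=F(z,y)+F_y(z,y)\,t+G(z,y,t)\,t^2,
\]
and put $y_\eps=y+\eps^{Nn}F_yQ\theta$. Then $(f,y_\eps)$ satisfies~\eqref{perturbed} as soon as
\begin{equation}
\theta+\eps^{Nn}Q\,\theta^2\,G(f,y,\eps^{Nn}F_yQ\theta)=1.
\end{equation}
By the implicit function theorem, this equation has a holomorphic solution $\theta$ close to $1$. It is defined for $|f|<c$, for small $\eps$, and near any given point of $\cP'$.

The map $(f,y_\eps)$ is a map between two finite covers of degree $n$. It separates the sheets over a general point, because $y$ does, and its source is smooth. So it is the normalization of $\cY$. In other words, over the disk the family $\cX$ is the original family of covers $f$, independent of $\eps$.

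We have shown that along $\eps=0$ the family $\cX$ is flat, and its fiber is the cover obtained by attaching $T_N$ to $(C,f)$. Since $P(z_j)=0$, the points $(z,y)=(z_j,i)$ are sections of $\cY$ for all $\eps$. At $\eps=0$ they are smooth points of the fibers, and wherever this remains true, the local degree of $z$ at them is $a^j_i$. The points $p_i$ are the sections $v^{-1}=0$, $w'=\zeta^i$.

Flatness, smoothness at these sections, and the conditions on the fibers in the definition of $\oH_{g+Ne}$ are Zariski open conditions. So they hold on a neighborhood $U$ of $\cP'\times\{0\}$, and we obtain the morphism $\mu$.

For $\eps\neq 0$, the fiber is a smooth curve with two functions $z$ and $y$, and $w'=y/(\eps^Nz^{k+N})$. So $y$ satisfies~\eqref{conditions} with $k+N$ in place of $k$ and with $\lambda=\eps^N$. This gives the factorization.
\end{proof}

\subsection{Proof of the theorem}\label{end1}
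Let $\alpha\in A^*(H_{g+Ne}\times S)$. By Theorem~\ref{severi}, there is a polynomial $\tau$ in $\kappa_1,\kappa_2,\dots$, with coefficients in $A^*(S)$, such that $\beta=\alpha-\tau$ pulls back to zero on $\cP_{g+Ne,k+N}\times S$. Let $\overline\beta$ be an extension of $\beta$ to $\oH_{g+Ne}\times S$.

By Lemma~\ref{family}, the class $\mu^*\overline\beta$ on $U\times S$ vanishes for $\eps\neq 0$. So it is the push-forward of a class on the divisor $\eps=0$. The normal bundle of this divisor is trivial, and therefore the restriction of $\mu^*\overline\beta$ to it is zero.

By Lemma~\ref{family} again, this restriction is the image of $s_N(\beta)$ under the isomorphism~\eqref{iso}. Hence $s_N(\beta)=0$, and by Lemma~\ref{well-defined},
\[
s_N(\alpha)=s_N(\tau)=\tau.
\]
Conversely, Lemma~\ref{well-defined} shows that every such polynomial is in the image of $s_N$. By Lemma~\ref{vanishing}, only $\kappa_1,\dots,\kappa_{\lfloor n/2\rfloor-1}$ can be nonzero. This proves Theorem~\ref{main}.\qed

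\subsection{Proofs of the corollaries}\label{corollaries}

\begin{proof}[Proof of Corollary~\ref{limit}]
By Theorem~\ref{main} and Lemma~\ref{well-defined}, each component of an element of the inverse limit is a polynomial in $\kappa_1,\dots,\kappa_{\lfloor n/2\rfloor-1}$. The polynomials of a given codimension form a finite-dimensional space. The kernels of its maps to the groups $A^d(H_{g+Ne})$ decrease with $N$, so they stabilize. Hence a single polynomial represents all the components.

The restriction from $H_g$ to $H_g^\circ$ is surjective on Chow groups, commutes with $s_N$, and kills the $\kappa$-classes. So in the range of Theorem~\ref{main}, the map $s_N\colon A^d(H^\circ_{g+Ne})\to A^d(H^\circ_g)$ is zero for $d>0$. As $g$ is arbitrary, the limit is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{points}]
Choose a smooth projective scheme $S$ with a surjective generically finite morphism $\nu\colon S\to\hH$. Let $\gamma\in A^*(\oH_{g+Ne}\times S)$ be the pull-back of the class of the diagonal of $\hH$. By Theorem~\ref{main}, applied to each component of $S$, we have on $H_g\times S$
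\begin{equation}
\iota_N^*\gamma=1\times\gamma_0+\sum_{i>0}\tau_i\times\gamma_i.
\end{equation}
Here the $\tau_i$ are monomials of positive degree in the $\kappa$-classes, and $\gamma_i\in A^*(S)$.

Restricting to a point $a\in H_g$, we get $\nu^*[\iota_N(a)]=\gamma_0$, which does not depend on $a$. Since $\nu^*$ is injective, the first statement follows.

Every class in $H^*(\hH,\Q)$ has the form $\nu_*c$. Its pull-back to $H_g$ is the push-forward of $\iota_N^*\gamma\cdot c$ along $S$, that is, $\int_S\gamma_0c+\sum_{i>0}\tau_i\int_S\gamma_ic$. This proves the second statement.
\end{proof}

\end{document}
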